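\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{thm}{section}
\def\pf{\noindent\emph{Proof: }}
\def\eop{\hfill$\square$\medskip}
\newcommand{\w}{\mathbf w}
\newcommand{\K}{\mathbb K}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title{Holomorphic curves in Explicit Hypersurfaces of Linear Degree: Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 2$ and $d\geq 260n$, we write down a smooth hypersurface of degree $d$ in $\mathbb{CP}^n$, with integer coefficients, such that neither it nor its complement contains an entire curve. Such hypersurfaces were recently shown to exist, but the known constructions required a degree quadratic in $n$. The proof follows the tropical part of a holomorphic disk near a union of hyperplanes. It also gives hyperbolic hypersurfaces of linear degree over non-archimedean fields of any characteristic.
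\end{abstract}

\tableofcontents

\section{Introduction}

Our results concern one particular polynomial, which takes a page to define. This introduction only describes them. The precise statements are Theorems \ref{main} and \ref{nonarch}.

By a theorem of Brody \cite{brody}, a compact complex manifold is hyperbolic exactly when it contains no entire curve. Kobayashi \cite{kobayashi} conjectured that a general hypersurface of large degree in $\mathbb{CP}^n$ is hyperbolic, and that its complement is too. The degree must grow at least linearly with $n$, because every hypersurface of degree at most $2n-3$ contains a line. For very large degrees the conjecture was proved in \cite{siu} and \cite{brotbek}; see \cite{xz} for recent work on surfaces. The recent preprint \cite{khc} shows that almost every hypersurface is hyperbolic in the conjectured degrees, which start at about $2n$.

A theorem about almost every polynomial does not certify any given one, and the construction of examples is a problem with its own history. Surfaces in $\mathbb{CP}^3$ were found in \cite{bg}, and examples in all dimensions in \cite{mn}. The degree was lowered to $16(n-1)^2$ in \cite{sy}, to $4(n-1)^2$ in \cite{sz1}, and to $(n+2)^2/4$ by Huynh in \cite{huynh2}. Degree $2n$ was reached by Duval for $n=3$ in \cite{duval}, and by Huynh for $n\leq 6$ in \cite{huynh1}. As far as we know, no construction valid in all dimensions has had less than quadratic degree.

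The work closest to ours is that of Duval and Huynh, which builds on the deformation method of Shiffman and Zaidenberg \cite{sz2}. The hypersurface is deformed to a union of hyperplanes in a succession of steps, each at its own scale. One then tries to show that a limit of entire curves omits too many hyperplanes. The difficulty is that at any step the limit may fall into one more hyperplane. It can fall about $n$ times, and in \cite{huynh2} each fall can destroy what is known about a number of hyperplanes comparable to $n$. This is the source of the quadratic bound.

The idea we take from Parker's exploded fibrations \cite{parker} is that the ordinary limit is only half of what a degenerating holomorphic curve remembers. That limit is its smooth part. There is also a tropical part, which records the orders of the coordinates that tend to zero. Once those orders are known, one may divide by the small coordinates and continue to make estimates. We use none of the theorems of \cite{parker}, but we work with disks in this way. We keep the successive scales of Duval and Huynh, and take no limit of hypersurfaces. Instead we measure the order of each linear form on one disk, and divide the equation by a monomial chosen according to these orders. Each scale then gives an implication of the form `where the disk meets this hyperplane, it is very close to that one', and a fall costs only a bounded number of implications. We arrange the implications along an expander graph, so that those which survive force the disk to omit half of the hyperplanes.

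The aim of this paper is to solve the construction problem up to a constant factor in the degree, with a closed formula for the equation (Theorem \ref{main} on page \pageref{main}). We do not reach the optimal constant. Over $\mathbb C$, existence in our degrees already follows from \cite{khc}, and what is new is the example. Our constant $260$ is large, and the coefficients are enormous. The argument uses no measure theory and no jets, so it also applies over fields such as $\mathbb C_p$, and in positive characteristic. There it shows, for instance, that a very general hypersurface of degree at least $260n$ contains no elliptic curve. For rational curves a much better bound is in \cite{rw}; we know of no earlier linear bound for elliptic curves in positive characteristic.

\section{Definitions}

\subsection{Hyperplanes}

Fix integers $n\geq 2$, $m$ and $d$ such that
\[q:=m^2\geq 44n,\qquad d\geq 5q.\]
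The choice $m=\lceil\sqrt{44n}\,\rceil$ gives $q\leq 52n$, so every $d\geq 260n$ is allowed. Set
\[b:=d+1,\qquad \Lambda:=d^{40n},\qquad \kappa:=q^{-n-2}.\]
On $\mathbb C^{n+1}$, with coordinates $w=(w_0,\dotsc,w_n)$, we shall use the following linear forms and Hermitian norm:
\[\ell_j(w):=\sum_{i=0}^n j^iw_i\quad(1\leq j\leq q),\qquad \abs w^2:=\sum_{j=1}^q\abs{\ell_j(w)}^2.\]

\begin{lemma}\label{position}
For any $w$, at most $n$ of the forms satisfy $\abs{\ell_j(w)}<\kappa\abs w$. If $P$ is a form of degree $d$ whose coefficients have absolute value at most $1$, then $\abs{P(w)}\leq b^\Lambda\abs w^d$.
\end{lemma}

\pf We have $\ell_j(w)=p(j)$, where $p(T)=\sum w_iT^i$. Lagrange interpolation on a set $J$ of $n+1$ indices gives $\abs{\ell_k(w)}\leq (n+1)q^n\max_{j\in J}\abs{\ell_j(w)}$ for all $k$. Therefore $\max_{j\in J}\abs{\ell_j(w)}\geq\kappa\abs w$.

Interpolation on $\{1,\dotsc,n+1\}$ also gives $\abs{w_i}\leq (n+1)(n+2)^n\abs w\leq b^{n+1}\abs w$. There are at most $b^n$ monomials of degree $d$, and $n+d(n+1)\leq\Lambda$. \eop

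\subsection{Entire curves and Brody curves}

An entire curve is a nonconstant holomorphic map from $\mathbb C$. Given a holomorphic map $f:\mathbb C\longrightarrow\mathbb{CP}^n$, choose a holomorphic lift $\w$ to $\mathbb C^{n+1}-\{0\}$, and set
\[f^\#:=\frac{\abs{\w\wedge\w'}}{\abs\w^2},\qquad\text{so that}\qquad \Delta\log\abs\w=2(f^\#)^2.\]
We shall call $f$ a Brody curve if $f^\#\leq f^\#(0)=1$ everywhere. The following facts will be quoted.
\begin{enumerate}
\item Given an entire curve in $\mathbb{CP}^n$, some sequence of reparametrizations of disks in it converges locally uniformly to a Brody curve \cite{brody}.
\item A compact complex space with no entire curve is Kobayashi hyperbolic \cite{brody}.
\item If neither a hypersurface $X\subset\mathbb{CP}^n$ nor its complement contains an entire curve, then the complement is complete hyperbolic and hyperbolically embedded in $\mathbb{CP}^n$ \cite{green}.
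\end{enumerate}

\subsection{The graph}

Identify $\{1,\dotsc,q\}$ with $(\mathbb Z/m)^2$ by writing $j=1+u+mv$ with $0\leq u,v<m$. Let $\pi_1,\dotsc,\pi_4$ be the permutations which send $(u,v)$ to
\[(u+2v,v),\qquad(u+2v+1,v),\qquad(u,v+2u),\qquad(u,v+2u+1).\]
For $s=(i-1)q+j$, draw an arrow numbered $s$ from $k(s):=j$ to $a(s):=\pi_i(j)$. There are $4q$ arrows, and four start at each vertex.

Forgetting directions gives the $8$-regular multigraph of Margulis, Gabber and Galil \cite{gg}. The second largest eigenvalue of its adjacency matrix is at most $5\sqrt2$ for every $m$; see \cite[Theorem 8.2]{hlw}. Computing the Rayleigh quotient of a characteristic function shows that at least $(8-5\sqrt 2)\abs U(q-\abs U)/q$ edges join a set $U$ of vertices to its complement. Each $\pi_i$ has as many arrows entering $U$ as leaving it, so
\begin{equation}\label{expansion}
\#\{\text{arrows leaving }U\}\geq\frac{8-5\sqrt2}{2}\cdot\frac{\abs U(q-\abs U)}q.
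\end{equation}

The next lemma is the familiar tolerance of an expander to faults.

\begin{lemma}\label{trapped}
Delete at most $5n$ arrows. Call a vertex trapped if at most $n$ vertices, including itself, can be reached from it along the remaining arrows. Then fewer than $q/2$ vertices are trapped.
\end{lemma}

\pf The set reached from a trapped vertex has at most $n$ elements, and no remaining arrow leaves it. Suppose that at least $q/2$ vertices are trapped. Adding such sets one at a time, we obtain a set $U$ with $(q-n)/2\leq\abs U\leq(q+n)/2$ which no remaining arrow leaves. By (\ref{expansion}), the number of arrows that were deleted is then at least
\[\frac{8-5\sqrt2}8\left(q-\frac{n^2}q\right)>0.116\cdot 43.9\,n>5n.\]
This is a contradiction. \eop

\subsection{The polynomial}

For $1\leq s\leq 4q$, set
\[e_j(s):=5-\#\{s'\leq s\text{ such that }k(s')=j\}.\]
In words, every form starts with exponent $5$, and arrow $s$ lowers the exponent of $\ell_{k(s)}$ by one. It is important that $e_j(s)\geq1$ always. For $S\subset\{1,\dotsc,q\}$, define the following form of degree $d$:
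\[M_{S,s}:=\ell_{a(s)}^{\,N}\prod_{j\notin S}\ell_j^{\,e_j(s)},\qquad N:=d-\sum_{j\notin S}e_j(s).\]
As $\sum_je_j(s)=5q-s$, we have $1\leq N\leq d$.

We shall run through the list of arrows $n+1$ times. Let $L:=4q(n+1)$, and call the integers $1\leq\tau\leq L$ times. Write each time as
\[\tau=4q\,r(\tau)+s(\tau),\qquad 0\leq r(\tau)\leq n,\quad 1\leq s(\tau)\leq 4q,\]
and call $r(\tau)$ its round. Set $\gamma_\tau:=\Lambda^{L+2-\tau}$ for $1\leq\tau\leq L+1$, so that $\gamma_\tau=\Lambda\gamma_{\tau+1}$ and $\gamma_{L+1}=\Lambda$.

\begin{defn}\label{polynomial}
Given a form $P$ of degree $d$ whose coefficients have absolute value at most $1$, define
\[F:=P+\sum_{\tau=1}^L\ \sum_{\abs S=r(\tau)}b^{\gamma_\tau}M_{S,s(\tau)}.\]
We shall refer to the summand $b^{\gamma_\tau}M_{S,s(\tau)}$ as the term $(\tau,S)$.
\end{defn}

The sum of $M_{S,s}$ over all $S$ of size $r$ is the coefficient of $T^r$ in
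\[\ell_{a(s)}^{\,d-5q+s}\prod_{j=1}^q\left(\ell_j^{\,e_j(s)}+T\ell_{a(s)}^{\,e_j(s)}\right).\]
So $F-P$ can be evaluated with a number of additions and multiplications which is polynomial in $d$.

\subsection{The tropical part}\label{tropical}

In \cite{parker}, a small quantity is written $c\,\mathfrak t^x$, and $x$ is called its order. For us, $1/b$ takes the place of $\mathfrak t$, and a function will have order $x$ if its maximum on a certain set is $b^{-x}$. The tropical part of a disk will be the list of orders of the forms $\ell_j$ on it. The following example shows how orders will be used.

\begin{example}\rm
Suppose that holomorphic functions bounded by $1$ satisfy
\[b^{2\gamma}y_iy_kh+b^\gamma y_iy_a+e=0,\qquad\text{so that}\qquad y_a+b^\gamma y_kh=-\frac e{b^\gamma y_i}.\]
\begin{enumerate}
\item If the order of $y_i$ is much less than $\gamma$, the right hand side is a small holomorphic function. Then $y_a$ is small at each zero of $y_k$. This holds even where $y_i$ vanishes too, although there the original equation only says that $e=0$.
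\item If the order of $y_i$ is much greater than $\gamma$, the term $b^\gamma y_iy_a$ is negligible, and can be absorbed into $e$.
\item If the order of $y_i$ is comparable to $\gamma$, we learn nothing. For instance, $y_i=b^{-\gamma}$, $h=0$ and $e=-y_a$ is a solution for any $y_a$ and $y_k$.
\end{enumerate}
\end{example}

For a given $y_i$, the third case can occur at only one of our scales. We now make this precise.

\begin{defn}
A tropical position is a point $x\in[0,\infty]^q$ with at most $n$ coordinates greater than or equal to $2\Lambda$. For $1\leq\tau\leq L+1$, set
\[I_\tau:=\{j\text{ such that }x_j\geq2\gamma_\tau\}.\]
A time $\tau\leq L$ is active if $\abs{I_\tau}=r(\tau)$, and resonant if $I_{\tau+1}\neq I_\tau$.
\end{defn}

Fix a tropical position $x$. The sets $I_\tau$ increase with $\tau$ and have at most $n$ elements, so at most $n$ times are resonant. Let $r_*$ be the least $r\geq0$ such that $\abs{I_{4q(r+1)+1}}\leq r$. Then $r_*\leq n$. Set
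\[\tau_*:=4q(r_*+1),\qquad I:=I_{\tau_*+1},\qquad\xi:=\gamma_{\tau_*+1}\geq\Lambda.\]
If $1\leq r\leq r_*$, then $\abs{I_{4qr+1}}\geq r$ because $r_*$ is minimal. Therefore
\begin{equation}\label{ahead}
\abs{I_\tau}\geq r(\tau)\qquad\text{for all }\tau\leq\tau_*.
\end{equation}
As $\abs I\leq r_*$, every time in round $r_*$ is active.

\begin{defn}
A term $(\tau,S)$ with $\tau\leq\tau_*$ is visible if $S=I_\tau$, and hidden otherwise. For $\tau\leq\tau_*$, let $E_\tau$ be $F$ minus the sum of the visible terms with time at most $\tau$.

For an arrow $s$, let $\tau(s)\leq\tau_*$ be the first active time with $s(\tau)=s$. The arrow is good if $k(s)\notin I$ and $\tau(s)$ is not resonant. A vertex is trapped if it is trapped after all arrows which are not good have been deleted.
\end{defn}

\begin{lemma}\label{decomposition}
The following hold for any tropical position.
\begin{enumerate}
\item\label{few} Fewer than $q/2$ vertices are trapped, and every vertex of $I$ is trapped.
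\item\label{hidden} A hidden term $(\tau,S)$ has a factor $\ell_i$ with $i\in I_\tau$.
\item\label{visible} If $k\notin I$, then every visible term has a factor $\ell_k$.
\item\label{split} Let $s$ be a good arrow from $k$ to $a$. Set $\tau=\tau(s)$ and $A=\prod_{j\notin I_\tau}\ell_j^{\,e_j(s)}$. Then there are a polynomial $H$ and an integer $1\leq N\leq d$ such that
\[F=b^{\gamma_\tau}A\left(\ell_a^N+\ell_kH\right)+E_\tau.\]
Moreover $x_k<2\xi$, and $x_j<2\gamma_{\tau+1}$ for all $j\notin I_\tau$.
\end{enumerate}
\end{lemma}

\pf At most $4n$ arrows start in $I$. Distinct arrows have distinct times $\tau(s)$, so at most $n$ have a resonant time. Item \ref{few} now follows from Lemma \ref{trapped} and the fact that no good arrow starts in $I$.

For item \ref{hidden}, inequality (\ref{ahead}) gives $\abs S\leq\abs{I_\tau}$. As $S\neq I_\tau$, there is some $i\in I_\tau-S$, and $e_i\geq1$. For item \ref{visible}, note that $k\notin I_\tau=S$ and $e_k\geq1$.

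In item \ref{split}, the visible term at time $\tau$ is $b^{\gamma_\tau}A\ell_a^N$. Consider a visible term at an earlier time $\tau'$. This time is active. We claim that $s(\tau')<s$. If not, the time $\tau''=4q\,r(\tau')+s$ satisfies $\tau''\leq\tau'<\tau$, and by (\ref{ahead}),
\[r(\tau')\leq\abs{I_{\tau''}}\leq\abs{I_{\tau'}}=r(\tau').\]
So $\tau''$ is active, contradicting the definition of $\tau(s)$.

It follows that $e_j(s(\tau'))\geq e_j(s)$ for all $j$, with strict inequality for $j=k$. Since $I_{\tau'}\subset I_\tau$ and $k\notin I_\tau$, the visible term at time $\tau'$ is divisible by $A\ell_k$. This proves the formula for $F$. The two inequalities restate that $k\notin I$ and that $I_{\tau+1}=I_\tau$. \eop

\section{Estimates}

The estimates in this section use only the three circles theorem and Harnack's inequality. We shall study a holomorphic map $\w$ from the open unit disk to $\mathbb C^{n+1}$, under the following assumptions.
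\begin{enumerate}
\item We have $\kappa^{-1}b^{-\Lambda}\leq\abs\w\leq1$ everywhere. This rules out bubbling in the smooth part, and will be arranged by Brody's lemma. By Lemma \ref{position}, at each point at most $n$ of the functions $y_j:=\ell_j(\w)$ have absolute value less than $b^{-\Lambda}$.
\item The function $u:=F(\w)$ either vanishes identically or has no zeros. The first case is for the hypersurface, and the second for its complement.
\end{enumerate}
Define the tropical part $x$ of $\w$ by
\[\max_{\abs z\leq1/4}\abs{y_j(z)}=b^{-x_j}.\]
The first assumption shows that $x$ is a tropical position, so the notation of section \ref{tropical} applies. Our goal is Proposition \ref{omission}, which says that $\w$ omits more than half of the hyperplanes on a smaller disk.

\begin{lemma}\label{error}
For $\abs z\leq1/2$ and $\tau\leq\tau_*$, we have $\abs{E_\tau(\w)}\leq b^{2\gamma_{\tau+1}}$. On the whole unit disk, $\abs u\leq b^{2\gamma_1}$.
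\end{lemma}

\pf The three circles theorem with radii $1/4$, $1/2$ and $1$ gives $\abs{y_j}\leq b^{-x_j/2}$ for $\abs z\leq1/2$. By item \ref{hidden} of Lemma \ref{decomposition}, each hidden term is therefore bounded by $1$ there. Terms with time greater than $\tau$ are bounded by $b^{\gamma_{\tau+1}}$, and so is $P(\w)$, by Lemma \ref{position}. The number of summands is at most $L2^q+1\leq b^\Lambda\leq b^{\gamma_{\tau+1}}$. This proves the first bound. For the second, every summand of $F$ is bounded by $b^{\gamma_1}$. \eop

To divide by $y_j$, we need a lower bound for it on small circles. Set $\rho:=1/(16\gamma_1)$.

\begin{lemma}\label{mean}
If $\abs{z_0}\leq1/4$, $x_j<\infty$, and $r$ is $\rho$ or $2\rho$, then the mean of $-\log_b\abs{y_j}$ on the circle $\abs{z-z_0}=r$ is at most $d^4x_j$.
\end{lemma}

\pf For $0<t\leq3/4$, let $\mu(t):=-\log_b\sup_{\abs{z-z_0}<t}\abs{y_j}$. This is nonnegative, and concave as a function of $\log t$. Also $\mu(1/2)\leq x_j$. Using the radii $r/2$, $1/2$ and $3/4$ gives
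\[\mu(r/2)\leq\frac{\log(3/(2r))}{\log(3/2)}\,x_j\leq3x_j\log(2/\rho).\]
The Poisson integral of $-\log_b\abs{y_j}$ over our circle is a nonnegative harmonic function, bounded above by $-\log_b\abs{y_j}$. By Harnack's inequality, on the disk of radius $r/2$ it is at least a third of its value at the center. So the mean is at most $3\mu(r/2)\leq9x_j\log(2/\rho)$. Finally,
\[9\log(2/\rho)=9\log32+360\,n(L+1)\log d\leq d^4,\]
because $L+1\leq d(n+1)$ and $d\geq220n$. \eop

The next lemma turns each good arrow into an implication.

\begin{lemma}\label{implication}
Suppose that $\abs{z_0}\leq1/4$, and that $y_{k_0}(z_0)=0$ for some $k_0\notin I$. Then for every good arrow from $k$ to $a$,
\[\abs{y_a(z_0)}^d\leq b^{3d^4\xi}\abs{y_k(z_0)}+b^{-\Lambda\xi/2}.\]
\end{lemma}

\pf First we show that
\begin{equation}\label{u}
\abs u\leq b^{2\xi+1}\qquad\text{for }\abs{z-z_0}\leq2\rho.
\end{equation}
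All visible terms vanish at $z_0$, by item \ref{visible} of Lemma \ref{decomposition}. So Lemma \ref{error} with $\tau=\tau_*$ gives $\abs{u(z_0)}\leq b^{2\xi}$. If $u$ vanishes identically, there is nothing to prove. Otherwise $v:=2\gamma_1-\log_b\abs u$ is a nonnegative harmonic function. Harnack's inequality on the disk of radius $1/2$ around $z_0$ gives, for $\abs{z-z_0}\leq2\rho$,
\[v(z)\geq(1-8\rho)(2\gamma_1-2\xi)\geq2\gamma_1-2\xi-1.\]
This is (\ref{u}).

Now use the notation of item \ref{split} of Lemma \ref{decomposition}. The functions
\[h:=H(\w),\qquad\psi:=y_a^N+y_kh\]
are holomorphic, and
\[b^{\gamma_\tau}A(\w)\,\psi=u-E_\tau(\w).\]
As $\xi\leq\gamma_{\tau+1}$, Lemma \ref{error} and (\ref{u}) bound the right hand side by $b^{3\gamma_{\tau+1}}$ for $\abs{z-z_0}\leq2\rho$. So on the circle of radius $2\rho$,
\[\log_b\abs\psi\leq3\gamma_{\tau+1}-\gamma_\tau-\log_b\abs{A(\w)}.\]
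The form $A$ has at most $d$ linear factors, each of order less than $2\gamma_{\tau+1}$. By Lemma \ref{mean}, the nonnegative function $-\log_b\abs{A(\w)}$ has mean at most $2d^5\gamma_{\tau+1}$ on this circle. Its Poisson integral is at most three times that on the disk of radius $\rho$. Since $\log\abs\psi$ is subharmonic, we obtain
\[\log_b\abs\psi\leq(3+6d^5)\gamma_{\tau+1}-\gamma_\tau\leq-\frac{\gamma_\tau}2\leq-\frac{\Lambda\xi}2\qquad\text{for }\abs{z-z_0}\leq\rho.\]

In particular, $\abs{y_kh}\leq2$ on the circle of radius $\rho$. Apply Lemma \ref{mean} to $y_k$, which has order less than $2\xi$. As $\log\abs h$ is subharmonic,
\[\log_b\abs{h(z_0)}\leq1+2d^4\xi\leq3d^4\xi.\]
The lemma follows, because $\abs{y_a}^d\leq\abs{y_a}^N\leq\abs h\abs{y_k}+\abs\psi$. \eop

These implications can be composed $n$ times. We state this with an arbitrary base, because it will be used again in section \ref{hyperbolicity}.

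\begin{lemma}\label{propagation}
Fix a tropical position and a real number $\beta\geq2$. Let $t_1,\dotsc,t_q$ be nonnegative numbers, of which at most $n$ are less than $\beta^{-\Lambda}$. Suppose that
\[t_a^d\leq\beta^{3d^4\xi}t_k+\beta^{-\Lambda\xi/2}\]
for every good arrow from $k$ to $a$. If $t_{k_0}=0$, then $k_0$ is trapped.
\end{lemma}

\pf For $0\leq i\leq n$, set $\lambda_i:=\frac12\Lambda\xi(2d)^{-i}$. As $\Lambda=d^{40n}$ and $\xi\geq\Lambda$, we have $\lambda_i\geq8d^4\xi>\Lambda$. If $i<n$ and $t_k\leq\beta^{-\lambda_i}$, then along a good arrow from $k$ to $a$,
\[t_a^d\leq2\beta^{3d^4\xi-\lambda_i}\leq\beta^{-\lambda_i/2},\qquad\text{so}\qquad t_a\leq\beta^{-\lambda_{i+1}}.\]
By induction, $t_a<\beta^{-\Lambda}$ for every $a$ which is reached from $k_0$ by at most $n$ good arrows. So there are at most $n$ such vertices.

The set reached by at most $i$ arrows grows strictly with $i$ until it becomes constant. If $k_0$ were not trapped, this set would therefore have at least $n+1$ elements for $i=n$. \eop

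\begin{prop}\label{omission}
More than $q/2$ of the functions $y_j$ have no zero in the disk $\abs z\leq1/4$.
\end{prop}

\pf By item \ref{few} of Lemma \ref{decomposition}, more than $q/2$ vertices are not trapped, and none of these is in $I$. Let $k_0$ be one of them, and suppose that $y_{k_0}(z_0)=0$ with $\abs{z_0}\leq1/4$. By Lemma \ref{implication}, we may apply Lemma \ref{propagation} with $\beta=b$ and $t_j=\abs{y_j(z_0)}$. It says that $k_0$ is trapped, which is a contradiction. \eop

\section{Hyperbolicity}\label{hyperbolicity}

\begin{thm}\label{main}
Let $F$ be the form of Definition \ref{polynomial}, and let $X\subset\mathbb{CP}^n$ be its zero set. Then neither $X$ nor its complement contains an entire curve. So $X$ is Kobayashi hyperbolic, and its complement is complete hyperbolic and hyperbolically embedded in $\mathbb{CP}^n$.

If $P=w_0^d+\dotsb+w_n^d$, then $F$ has integer coefficients and $X$ is smooth.
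\end{thm}

This gives an explicit smooth example for every $n\geq2$ and every $d\geq260n$. As $P$ is arbitrary, it also gives an explicit open set of examples in each of these degrees.

Besides Proposition \ref{omission}, the proof needs to know that a Brody curve cannot omit many hyperplanes on a large disk. The following lemma is a crude effective form of the classical theorem on $2n+1$ hyperplanes (see \cite{green}). Its proof is potential theoretic, in the spirit of \cite{es}. Set
\[R:=8\kappa^{-8}.\]

\begin{lemma}\label{picard}
Let $f$ be a Brody curve in $\mathbb{CP}^n$.
\begin{enumerate}
\item\label{lift} On the disk $\abs z<R$, the map $f$ has a holomorphic lift with $e^{-R^2/2}\leq\abs\w\leq1$.
\item\label{meets} At most $q/2$ of the hyperplanes $\{\ell_j=0\}$ are omitted by $f$ on the disk $\abs z\leq R/4$.
\end{enumerate}
\end{lemma}

\pf Take any lift $\w$ on $\mathbb C$. Let $\phi_r$ be the harmonic function on $\abs z<r$ with the same boundary values as $\log\abs\w$. Since $0\leq\Delta\log\abs\w\leq2$, the maximum principle gives
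\begin{equation}\label{poisson}
\phi_r-\frac{r^2-\abs z^2}2\leq\log\abs\w\leq\phi_r.
\end{equation}
Dividing $\w$ by a holomorphic function with absolute value $e^{\phi_R}$ proves item \ref{lift}.

For item \ref{meets}, normalize so that $\abs{\w(0)}=1$. Let $T(r)$ be the mean of $\log\abs\w$ on the circle $\abs z=r$. Then
\begin{equation}\label{growth}
\log r\leq T(r)\leq r^2/2.
\end{equation}
The upper bound is (\ref{poisson}) at $z=0$. For the lower bound, $f^\#(0)=1$ says that the component of $\w'(0)$ orthogonal to $\w(0)$ is a unit vector. The inner product of $\w$ with this vector is a holomorphic function $z+O(z^2)$ which is bounded by $\abs\w$. Jensen's formula now gives the bound.

Suppose that more than $q/2$ hyperplanes are omitted. Set $c:=\log(1/\kappa)$ and
\[v_j:=\log\abs\w-\log\abs{\ell_j(\w)}\geq0.\]
By Lemma \ref{position}, at each point at most $n$ of the $v_j$ exceed $c$. We may therefore choose a set $J$ of $21n$ omitted hyperplanes with $v_j(0)\leq c$.

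For $j\in J$, the function $v_j$ is subharmonic on $\abs z\leq R/4$, and its mean on the circle of radius $r$ is $T(r)+v_j(0)$. If $2r\leq R/4$, comparison with the Poisson integral over the circle of radius $2r$ gives $v_j\leq3(T(2r)+c)$ on the circle of radius $r$. So on that circle,
\[\sum_{j\in J}v_j\leq3n\,(T(2r)+c)+21nc.\]
Taking means gives $21\,T(r)\leq3\,T(2r)+24c$, which can be written as
\[T(2r)-\tfrac43c\geq7\left(T(r)-\tfrac43c\right).\]

Start at $r_0:=\kappa^{-2}$, where (\ref{growth}) gives $T(r_0)-\frac43c\geq\frac23c\geq1$. Choose $i$ with $r_0^3\leq2^i<2r_0^3$. Then $2^ir_0<R/4$, so we may double the radius $i$ times, and
\[7^i\leq T(2^ir_0)\leq4^ir_0^2/2.\]
This is impossible, because $(7/4)^i>2^{2i/3}\geq r_0^2$. \eop

Now suppose that $X$ or its complement contains an entire curve. Brody's lemma gives a Brody curve $f$ which is a limit of disks in that curve. By Hurwitz's theorem, $f$ either lies in $X$ or omits $X$.

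Take the lift from item \ref{lift} of Lemma \ref{picard}, and rescale the disk of radius $R$ to the unit disk. We have
\[\log(1/\kappa)+R^2/2\leq33\,q^{16(n+2)}\leq\Lambda\log b,\]
so both assumptions of section 3 hold. By Proposition \ref{omission}, $f$ omits more than $q/2$ of the hyperplanes on the disk $\abs z\leq R/4$. This contradicts item \ref{meets} of Lemma \ref{picard}. There are therefore no entire curves, and the statements about the Kobayashi metric follow from the theorems of Brody and Green quoted in section 2.2.

Finally, let $P$ be the Fermat polynomial, and let $p$ be a prime dividing $b=d+1$. Then $F\equiv P$ modulo $p$. As $p$ does not divide $d$, the reduction of $X$ modulo $p$ is smooth, so $X$ is smooth. This finishes the proof of Theorem \ref{main}.

\

The tropical part of a curve is easier to handle over a non-archimedean field, where orders add exactly under multiplication. Let $\K$ be an algebraically closed field of any characteristic, complete for a nontrivial non-archimedean absolute value. Its residue field is infinite, so we may choose $\alpha_1,\dotsc,\alpha_q$ in its valuation ring with distinct residues. From now on, set
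\[\ell_j(w):=\sum_i\alpha_j^iw_i,\qquad\abs w:=\max_i\abs{w_i}.\]
The Vandermonde determinants are units, so
\begin{equation}\label{ultra}
\abs w=\max_{j\in J}\abs{\ell_j(w)}\qquad\text{whenever }\abs J=n+1.
\end{equation}
Let $b$ now be any element of $\K$ with $\beta:=\abs b\geq2$, and define $F$ as in Definition \ref{polynomial}. Lemma \ref{decomposition} is purely algebraic, so it remains true.

As in \cite{cherry}, an entire curve over $\K$ is a nonconstant map to $\mathbb P^n$ given by $n+1$ everywhere convergent power series with no common zero.

\begin{thm}\label{nonarch}
The hypersurface $X=\{F=0\}\subset\mathbb P^n_\K$ contains no entire curve. It also contains no algebraic curve of geometric genus at most $10$.
\end{thm}

The forms $P$ which are allowed are Zariski dense, so $X$ may be chosen smooth. We shall use the standard facts about affinoid algebras in \cite{bgr}. The following lemma takes the place of section 3.

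\begin{lemma}\label{affinoid}
Let $U$ be a reduced affinoid over $\K$ whose supremum norm $\norm\cdot$ is multiplicative. Let $\w:U\longrightarrow\K^{n+1}$ be analytic, with $F(\w)=0$ and $\beta^{-1}\leq\abs\w\leq1$. Set $y_j=\ell_j(\w)$, and define $x$ by $\norm{y_j}=\beta^{-x_j}$. Then $x$ is a tropical position, and $y_k$ has no zero on $U$ unless $k$ is trapped.
\end{lemma}

\pf By (\ref{ultra}), at each point at most $n$ of the $\abs{y_j}$ are less than $\beta^{-1}$. So $x$ is a tropical position.

Consider a good arrow from $k$ to $a$, and define $\tau$, $A$, $h$ and $\psi$ as in the proof of Lemma \ref{implication}. Hidden terms have norm at most $1$, so $\norm{E_\tau(\w)}\leq\beta^{\gamma_{\tau+1}}$. We also have $\norm{A(\w)}\geq\beta^{-2d\gamma_{\tau+1}}$. As the norm is multiplicative,
\[\norm\psi\leq\beta^{(1+2d)\gamma_{\tau+1}-\gamma_\tau}\leq\beta^{-\Lambda\xi/2},\qquad\norm h\leq\norm{y_k}^{-1}\leq\beta^{2\xi}.\]
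So Lemma \ref{propagation} applies to the numbers $t_j=\abs{y_j(z)}$, for every $z\in U$. \eop

Suppose that $\w$ defines an entire curve in $X$. Below, all discs are closed and have radius in $\abs{\K^*}$. By Liouville's theorem, $\abs\w$ is not constant on some disc $D_0$. Let $r_0$ be the infimum of the radii of discs in $D_0$ on which $\abs\w$ is not constant. On $D_0$, the map $\w$ is Lipschitz, and $\abs\w$ is bounded below because the components of $\w$ generate the unit ideal. Therefore $r_0>0$.

Let $\nu$ bound the number of zeros in $D_0$ of each nonzero component of $\w$. Enlarging a disc in $D_0$ from radius $r'$ to radius $r$ multiplies the supremum of $\abs\w$ by at most $(r/r')^\nu$. Choose $r'<r_0\leq r$ with $(r/r')^\nu\leq2$, so that $\abs\w$ is not constant on some disc $D\subset D_0$ of radius $r$. Every point of $D$ is a center of $D$, and $\abs\w$ is constant on discs of radius $r'$. So after scaling $\w$, we have $\frac12\leq\abs\w\leq1$ on $D$.

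By Lemma \ref{affinoid}, at least $n+1$ of the $y_j$ have no zero on $D$. These have constant absolute value there. Then (\ref{ultra}) says that $\abs\w$ is constant on $D$, which is a contradiction.

Next, consider a nonconstant map to $X$ from a smooth projective curve of genus $g$. The moduli stack of stable maps to $\mathbb P^n$ is proper over $\mathbb Z$, by \cite{ao}. So our map extends to a stable map to $\mathbb P^n$ over the valuation ring. For each component $\Gamma$ of the special fiber, let $g_\Gamma$ be its geometric genus, and let $\nu_\Gamma$ be the number of points of its normalization which lie over nodes. We claim that $\nu_\Gamma\geq22$ if $\Gamma$ is not contracted.

Cover the complement of the nodes in $\Gamma$ by affine open sets $V$, on each of which some coordinate $w_i$ does not vanish. The points which reduce into $V$ form an affinoid with reduction $V$. Its norm is multiplicative because $V$ is integral. Dividing the coordinates by $w_i$ gives a map $\w$ on this affinoid with $\abs\w=1$. The resulting tropical position $x$ does not depend on $V$, and by (\ref{ultra}) at most $n$ of its coordinates are positive.

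So more than $q/2-n\geq21n$ indices $k$ are not trapped and have $x_k=0$. For each of these, Lemma \ref{affinoid} says that $y_k$ is a unit of norm $1$, so its reduction has no zero on $V$. On $\Gamma$, the reduction of $\ell_k$ is a nonzero section of a line bundle of positive degree. It must therefore vanish at a node. At most $n$ of these forms vanish at any one point, so $\nu_\Gamma>21$, as claimed.

Contracted components satisfy $2g_\Gamma-2+\nu_\Gamma>0$ by stability, and at least one component is not contracted. Therefore
\[2g-2=\sum_\Gamma(2g_\Gamma-2+\nu_\Gamma)\geq20.\]
This finishes the proof of Theorem \ref{nonarch}.

\begin{cor}
Over an uncountable algebraically closed field of any characteristic, a very general hypersurface of degree $d\geq260n$ in $\mathbb P^n$ contains no curve of geometric genus at most $10$.
\end{cor}

\pf Fix $g\leq10$ and $e\geq1$. By properness, the hypersurfaces which contain the image of a stable map of genus $g$ and degree $e$ form a closed subset of the space of hypersurfaces, defined over the prime field. The image of such a map contains a curve of geometric genus at most $10$. So Theorem \ref{nonarch}, applied to a field $\K$ of the same characteristic, shows that this closed subset is not the whole space. There are only countably many pairs $(g,e)$. \eop

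\end{document}
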